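\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\Ms}{\mathbb{M}}

\begin{document}

\title[Stationary Integral Varifolds from a Gauged Energy]{Stationary Integral Varifolds of Every Codimension from a Gauged Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} For a closed, oriented Riemannian manifold $M^n$ and any $2\leq k\leq n-1$, we introduce a family of energies $E_\ep$, obtained by coupling the homological singularities of Sobolev maps to an abelian gauge field of degree $k-1$. We show that every sequence of critical points with bounded energy concentrates as $\ep\to0$, along a subsequence, on a stationary \emph{integral} varifold of codimension $k$. No assumption of minimality, bounded index, or entropy type is needed. This gives a counterpart in all codimensions to the theorems of Hutchinson--Tonegawa in codimension one and Pigati--Stern in codimension two. We also prove that $E_\ep$ satisfies a Palais--Smale condition, and that it has critical values converging to Almgren's min-max widths. The same compactness argument establishes a Palais--Smale condition for the $p$-energy on $W^{1,p}(M,N)$, for every closed target $N$ and non-integer $p\in(1,n)$. As a result, the mountain pass energies between homotopy classes of maps are attained.
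\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed, oriented Riemannian manifold, fix a codimension $2\leq k\leq n-1$, and write $m:=n-k$. If $\vartheta$ is a closed $(k-1)$-form with integer periods on a closed manifold $N$, then each map $u\in W^{1,p}(M,N)$ with $p\in(k-1,k)$ has a \emph{homological singularity} $d(u^*\vartheta)$, which can be regarded as an $m$-cycle in $M$.

In \cite{St1}, Stern used these cycles to estimate the mountain pass energy $\gamma_p(u,v)$: the infimum of the levels of $E_p(w)=\int_M|dw|^p$ below which two maps $u,v$ can be joined by a path in $W^{1,p}(M,N)$. He bounded $\liminf_{p\to k}(k-p)\gamma_p(u,v)$ from below by a multiple of a min-max width for $m$-cycles, produced associated stationary $p$-harmonic maps, and asked how such maps behave as $p\to k$. Behind this question lies a more basic one. Is there, in each codimension, a family of local energies with the following properties?
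\begin{enumerate}
\item[(A)] Each energy has enough compactness for standard min-max methods.
\item[(B)] The min-max values converge to the min-max widths of the area functional.
\item[(C)] All critical points of bounded energy concentrate on stationary integral varifolds.
\end{enumerate}

In codimension one the answer is given by the Allen--Cahn energy, for which (C) is the theorem of Hutchinson and Tonegawa \cite{HT}; see \cite{Gua}, \cite{Dey} for the min-max theory. In codimension two, critical points of the Ginzburg--Landau energy \cite{BBO} and stationary $p$-harmonic maps to $S^1$ \cite{St2} give rise to stationary rectifiable varifolds, but integrality can fail in the Ginzburg--Landau setting \cite{PS2}. Pigati and Stern \cite{PS1} obtained (C) by passing to the self-dual abelian Higgs energy (see also \cite{PPS1}).

For $k\geq3$, $\Gamma$-convergence to area is known for energies of Ginzburg--Landau type \cite{ABO}, for the $p$-energy \cite{CFP}, \cite{CLOO}, and, when $k=3$, for the $SU(2)$ Yang--Mills--Higgs energy \cite{PPS2} (see also \cite{Ba}). As Parise, Pigati and Stern point out in \cite{PPS2}, one cannot expect (C) for the last of these, because of Taubes's non-minimal solutions. Two other lines of work are related. The viscosity method \cite{PiR} treats surfaces in any codimension under an entropy condition. Supercritical scalar equations can also blow up in high codimension \cite{WW}, although their energies do not approximate area variationally. To our knowledge, no family satisfying (A)--(C) has been found for any $k\geq3$. In this paper we construct one for every $k$.

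We keep from the map $u$ only the form $u^*\vartheta$, and we couple this form to a gauge field. For $r\in(1,2)$, let $\X^r$ be the set of pairs $z=(\alpha,F)$, where $\alpha$ is a $(k-1)$-form and $F$ is a closed $k$-form, both with coefficients in $L^r$, such that
\begin{equation}\label{quant}
\int_{\Delta+x}F-\int_{\partial\Delta+x}\alpha\in\Z
\end{equation}
in every coordinate chart, for every affine $k$-simplex $\Delta$ and almost every translate $\Delta+x$ contained in the chart. We call the distribution
$$T(z):=F-d\alpha$$
the \emph{singularity} of $z$. The basic example is $z=(A-u^*\vartheta,dA)$, with $A$ a smooth $(k-1)$-form and $u\in W^{1,r(k-1)}(M,N)$; here $T(z)=d(u^*\vartheta)$. On $\X^r$ we consider the energy
\begin{equation}\label{energy}
E_\ep(\alpha,F):=\int_Me_\ep(\alpha,F),\qquad e_\ep(\alpha,F):=\frac1r\left(|F|^r+|\alpha/\ep|^r\right).
\end{equation}

The set $\X^r$ is preserved by the addition of smooth pairs $(a,da)$ and by diffeomorphisms. As for stationary $p$-harmonic maps, we call $z$ a \emph{critical point} if the first variation of $E_\ep$ vanishes for both kinds of deformation. This means that
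\begin{equation}\label{outer}
d^*(|F|^{r-2}F)+\ep^{-r}|\alpha|^{r-2}\alpha=0,
\end{equation}
and that $\dv S(z)=0$, where $S(z)$ is the stress-energy tensor (\ref{stress}).

We let the exponent $r=r(\ep)$ tend to $1$ as $\ep\to0$, at any rate for which
\begin{equation}\label{regime}
\ep^{r-1}\to1\quad\text{and}\quad\frac{\ep^c}{r-1}\to0\text{ for every }c>0.
\end{equation}
One may take $r=1+|\log\ep|^{-2}$, for instance. Our main result is then property (C).

\begin{thm}\label{main} Let $\ep_i\to0$, and let $z_i$ be critical points of $E_{\ep_i}$ with $\sup_iE_{\ep_i}(z_i)<\infty$. After passing to a subsequence, there is a stationary integral $m$-varifold $V$ in $M$ such that
$$e_{\ep_i}(z_i)\,dv_g\rightharpoonup\|V\|,$$
and the sets $\spt T(z_i)$ converge to $\spt\|V\|$ in the Hausdorff sense. If $V=0$, then $z_i=0$ for large $i$.
\end{thm}

\begin{remark} The exponent has to vary with $\ep$. If $z$ is critical, then so is $dz$ for each $d\in\mathbb{N}$, with energy $d^rE_\ep(z)$, and this is incompatible with quantization for a fixed $r\in(1,2)$. There is a second difference from \cite{HT} and \cite{PS1}: like $W^{1,p}(M,N)$, our configuration space is not linear, and critical points have singularities (see Remark \ref{singrk}).

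Forms with integer fluxes were studied by Petrache and Rivi\`ere as weak $U(1)$-curvatures \cite{PR}, \cite{Pet}. The energy (\ref{energy}) can also be viewed as a strictly convex version of the flat norm at scale $\ep$ (cf. \cite{MV}).
\end{remark}

Since $E_\ep$ is strictly convex in the directions $(a,da)$, equation (\ref{outer}) can always be solved by minimization without changing $T(z)$. Property (A) therefore takes the following form.

\begin{thm}\label{psthm} Fix $\ep>0$ and $1<r\leq\frac{2n}{2n-1}$. Let $z_i\in\X^r$ be solutions of \eqref{outer} with bounded energy, such that $\dv S(z_i)\to0$ in the norm of $(C^1)^*$. Then a subsequence converges strongly in $L^r$ to a critical point of $E_\ep$.
\end{thm}

Next, for $1\leq j\leq k$ and $\xi\in H_{m+j}(M;\Z)$, let ${\bf L}_m(\xi)$ be the min-max mass of the $j$-parameter families of integral $m$-cycles which sweep out $\xi$. The definition is recalled in Section \ref{widths}; for $j=1$ it is the width used in \cite{St1}.

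\begin{thm}\label{minmax} For every nonzero $\xi\in H_{m+j}(M;\Z)$ and all small $\ep$, there is a critical point $z_\ep$ of $E_\ep$ such that $E_\ep(z_\ep)\to{\bf L}_m(\xi)>0$ as $\ep\to0$.
\end{thm}

Taking $\xi=[M]$ and applying Theorem \ref{main}, we recover Almgren's theorem \cite{A2} that $M$ contains a nonzero stationary integral $m$-varifold, without using almost minimizing varifolds.

The reason for integrality is that the form $\omega=|F|^{r-2}F$ behaves like a calibration. A maximum principle gives $|\omega|\leq1+o(1)$, and by (\ref{outer}), $*\omega$ is almost closed at scales $s\ll\ep$. It follows that $F$ loses almost no mass when it is averaged at such a scale. On the other hand, (\ref{quant}) says that the flux of $F$ through a $k$-cube of side $s$ is an integer, up to an error controlled by $\alpha$. The energy of $\alpha$ is exactly the remainder in the monotonicity formula. These facts give both a lower density bound and integrality, and they require no classification of entire solutions.

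Theorem \ref{main} leaves open the question from \cite{St1} about limits of ungauged $p$-harmonic maps. However, the proof of Theorem \ref{psthm} applies to the $p$-energy itself. Let $N\subset\R^L$ be a closed manifold with nearest-point projection $\pi_N$. For $\psi\in L^\infty\cap W^{1,p}(M,\R^L)$ and a smooth vector field $X$, consider the variation
\begin{equation}\label{mapvar}
u_t:=\pi_N(u+t\psi)\circ\exp(tX)^{-1}.
\end{equation}
Let $|\delta E_p|(u)$ be the supremum of $\frac{d}{dt}|_{t=0}E_p(u_t)$ over all pairs with $\|\psi\|_{L^\infty}+\|d\psi\|_{L^p}+\|X\|_{C^1}\leq1$.

\begin{thm}\label{pharm} Let $p\in(1,n)\setminus\mathbb{N}$. Every sequence $u_i\in W^{1,p}(M,N)$ with bounded energy and $|\delta E_p|(u_i)\to0$ has a subsequence converging strongly to a stationary $p$-harmonic map. Consequently, if $\max\{E_p(u),E_p(v)\}<\gamma_p(u,v)<\infty$, there is a stationary $p$-harmonic map $w$ with $E_p(w)=\gamma_p(u,v)$.
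\end{thm}

The second assertion sharpens (\cite{St1}, Theorem 1.5), where the energy of the critical point is located between $\gamma_p(u,v)$ and a relaxed level. Strong compactness for \emph{exact} solutions at non-integer exponents is a known phenomenon \cite{Wang}, \cite{NVV}. The difficulty here is that almost critical points satisfy no monotonicity formula.

\section{Preliminaries}

Except in Section \ref{maps}, we write
$$q:=\frac{r}{r-1},\qquad p:=r(k-1),$$
and we assume that $q\geq2n$, so that $k-1<p<k$. We identify $k$-forms with $m$-currents. We fix $R_0(M)\in(0,1)$ so small that $g$ is uniformly close to the Euclidean metric in normal coordinates on every ball of radius $4R_0$. All local computations take place in such charts.

\subsection{Forms with Integer Fluxes}

By Fubini's theorem, $\X^r$ is a closed subgroup of $L^r\times L^r$. In particular, it contains the closed linear space
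$$\mathcal{V}:=\{(a,da)\mid a,\,da\in L^r\},$$
in which smooth pairs are dense.

For a multi-index $I$ of length $k$, let $Q^I_s(x)$ be the $k$-cube with center $x$ and side $s$ which is parallel to the coordinate plane of $I$. We write $\Av^I_s\psi(x)$ for the average of $\psi$ over $Q_s^I(x)$, and $\Av_s\psi(x)$ for its average over the $n$-cube with the same center and side. The flux of $F$ through these $k$-cubes is
$$f^I_s(x):=\int_{Q^I_s(x)}F=s^k\Av^I_sF_I(x).$$
For almost every $x$ we have $\dist(f^I_s(x),\Z)\leq C\int_{\partial Q_s^I(x)}|\alpha|$, by (\ref{quant}). Since $F$ is closed, Cartan's formula also gives $\partial_lf^I_s(x)=\int_{\partial Q^I_s(x)}\iota_{\partial_l}F$ in the weak sense. Thus, if $U_s$ denotes the $ns$-neighborhood of a set $U$, then
\begin{align}
\int_U\dist(f^I_s,\Z)&\leq Cs^{k-1}\int_{U_s}|\alpha|,\label{flux1}\\
\int_U\left(|f^I_s|+s|\nabla f^I_s|\right)&\leq Cs^k\int_{U_s}|F|.\label{flux2}
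\end{align}

Our first lemma says that the quantization condition allows $d\alpha$ to be paired with H\"older continuous forms. It is in the spirit of the Jacobian estimates of \cite{JS} and the degree estimate of \cite{BBN}.

\begin{lem}\label{holder} Set $\gamma:=k-p\in(0,1)$. For $(\alpha,F)\in\X^r$ and every $k$-form $\zeta\in W^{1,q}\cap C^{0,\gamma}$,
$$\Big|\int_M\langle\alpha,d^*\zeta\rangle\Big|\leq C(M,r)\|\zeta\|_{C^{0,\gamma}}\int_M\left(|F|+|\alpha|+|\alpha|^r\right).$$
\end{lem}

\begin{proof} Using a partition of unity, we need only estimate $\langle D,\psi\rangle$, where $D=(d\alpha)_I$ is a component of $d\alpha$, and $\psi$ is a function supported in a fixed compact subset of a chart. The $L^1$ norms below are taken over a neighborhood of that subset.

With $Q=Q^I_s(x)$, we have $s^k\Av_s^ID(x)=\int_{\partial Q}\alpha$. If $|\int_{\partial Q}\alpha|\leq\frac12$, then (\ref{quant}) gives $|\int_{\partial Q}\alpha|\leq|\int_QF|$. Otherwise, at least half of $\int_{\partial Q}|\alpha|$ comes from the set where $|\alpha|>cs^{1-k}$, for a suitable $c=c(M)>0$. Hence
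$$\|\Av^I_sD\|_{L^1}\leq C\int|F|+\frac Cs\int_{\{|\alpha|>cs^{1-k}\}}|\alpha|.$$

Now $\Av^I_{2s}\psi=\Av^I_s\tilde\psi$, where $\tilde\psi$ is the average of $2^k$ translates of $\psi$ by vectors of length at most $Cs$. Therefore
$$|\langle D,\Av^I_s\psi-\Av^I_{2s}\psi\rangle|\leq Cs^\gamma\|\psi\|_{C^{0,\gamma}}\|\Av^I_sD\|_{L^1}.$$
We sum over $s=2^{-l}s_0$, $l\geq1$, where $s_0(M)$ is small. Since $1-\gamma=(r-1)(k-1)$, the sum of $s^{\gamma-1}$ over those $s$ with $|\alpha(x)|>cs^{1-k}$ is at most $C|\alpha(x)|^{r-1}$. The lemma follows, because $\Av^I_s\psi\to\psi$ in $W^{1,q}$ and $\|\Av^I_{s_0}D\|_{L^1}\leq C\int|\alpha|$.
\end{proof}

We also need a criterion for the vanishing of $T(z)$, with a threshold that does not degenerate as $r\to1$.

\begin{lem}\label{vanish} There is $\eta_1(M)>0$ with the following property. Let $z=(\alpha,F)\in\X^r$ with $F\in L^\infty$, and let $U$ be a ball of radius at most $R_0$. If
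$$\int_{B_s(x)}|\alpha|\leq\eta_1s^{n-k+1}$$
for all balls $B_s(x)\subset U$ of sufficiently small radius, then $T(z)=0$ in $U$.
\end{lem}

\begin{proof} Let $A\in W^{1,2n}(U)$ be a primitive of $F$, and set $\beta:=\alpha-A$. Since $A$ is bounded and $k\geq2$, the form $\beta$ satisfies the hypothesis on small Euclidean balls, with $C\eta_1$ in place of $\eta_1$. By (\ref{quant}) and Fubini's theorem, $\int_{\partial[x_0,\ldots,x_k]}\beta\in\Z$ for almost every choice of vertices $x_0,\ldots,x_k\in U$. We must show that $d\beta=0$.

Fix a smooth form $\beta'$ and a coordinate $k$-cube $Q\subset\subset U$. Divide $Q$ into cubes of side $\rho$, and triangulate these in the standard way. Then move each vertex $v$, independently, to a uniformly distributed point of the $n$-ball $B_\rho(v)$. Denote by $\tilde Q$ the resulting simplicial chain, and by $\tilde\tau$ the image of a $(k-1)$-simplex $\tau$.

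A point of $\tilde\tau$ with given barycentric coordinates has probability density at most $C\rho^{-n}$, since one of those coordinates is at least $1/k$. So for any $\phi\geq0$, the expectation of $\int_{\tilde\tau}\phi$ is at most
$$J_\tau(\phi):=C\rho^{k-1-n}\int_{\{\dist(\cdot,\tau)<\rho\}}\phi.$$
Call $\tau$ \emph{bad} if $\int_{\tilde\tau}\phi>KJ_\tau(\phi)$ for $\phi=|\beta|$ or for $\phi=|\beta-\beta'|$. This event has probability at most $2/K$. It is independent of the family of events for simplices disjoint from $\tau$, and at most $D=D(k)$ simplices meet $\tau$. With $K=8D$, the Lov\'asz local lemma \cite{EL} shows that with positive probability no simplex is bad.

Choose such a position of the vertices, for which all fluxes are integers. The integral of $\beta$ over the boundary of each $k$-simplex of $\tilde Q$ is then an integer of size at most $CK\eta_1$. It therefore vanishes if $\eta_1$ is small, and so $\int_{\partial\tilde Q}\beta=0$. The straight-line homotopy shows that the integrals of $\beta'$ over $\partial Q$ and $\partial\tilde Q$ differ by at most $C(Q,\beta')\rho$. Consequently,
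$$\Big|\int_{\partial Q}\beta'\Big|\leq C(Q,\beta')\rho+C\rho^{k-1-n}\int_{\{\dist(\cdot,\partial Q)<\rho\}}|\beta-\beta'|.$$

We integrate this inequality over the translates $Q+x$ lying in a compact subset of $U$, and let $\rho\to0$. This gives
$$\int\Big|\int_{\partial Q+x}\beta'\Big|\,dx\leq C(Q)\|\beta-\beta'\|_{L^1(U)}.$$
Letting $\beta'\to\beta$ in $L^1$, we find that $\Av^I_s(d\beta)_I=0$ for all $I$ and $s$. Hence $d\beta=0$.
\end{proof}

\subsection{The Stress-Energy Tensor and Monotonicity}

Write $e=e_\ep(z)$, and define the symmetric tensor $S=S(z)$ by
\begin{equation}\label{stress}
S(v,v):=e|v|^2-|F|^{r-2}|\iota_vF|^2-\ep^{-r}|\alpha|^{r-2}|\iota_v\alpha|^2.
\end{equation}
If $X$ is a smooth vector field of small $C^1$ norm, then $\exp(X)$ is a diffeomorphism, and it pulls $g$ back to $g+\mathcal{L}_Xg+O(\|X\|_{C^1}^2)$. Hence the push-forward $z_X$ of $z$ satisfies
\begin{equation}\label{expand}
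E_\ep(z_X)=E_\ep(z)+\int_M\langle S,\nabla X\rangle+O\big(\|X\|_{C^1}^2E_\ep(z)\big).
\end{equation}
Directly from (\ref{stress}), we have $-(r-1)e\,g\leq S\leq e\,g$, and
\begin{equation}\label{trace}
\tr S=(n-kr)e+|\alpha/\ep|^r=(n-p)e-|F|^r.
\end{equation}

If $\dv S=0$, testing with radial vector fields gives
$$s\frac{d}{ds}\int_{B_s(x)}e\geq\int_{B_s(x)}\tr S-Cs^2\int_{B_s(x)}e$$
for almost every $s\leq R_0$. The two expressions in (\ref{trace}) now lead to two monotonicity formulas. For a suitable $C_0(M)$, set
$$\Theta(x,s):=\exp(C_0s)\,s^{kr-n}\int_{B_s(x)}e.$$
Then
\begin{align}
\partial_s\Theta(x,s)&\geq s^{kr-n-1}\int_{B_s(x)}|\alpha/\ep|^r,\label{mono1}\\
\partial_s\Big(\exp(C_0s)\,s^{p-n}\int_{B_s(x)}e\Big)&\geq-Cs^{p-1}\|F\|^r_{L^\infty}.\label{mono2}
\end{align}

Next, we introduce the notation
$$\omega:=|F|^{r-2}F,\qquad h:=\ep^{-r}|\alpha|^{r-2}\alpha.$$
Both forms belong to $L^q$, and (\ref{outer}) reads $d^*\omega=-h$. The following estimate rests on Uhlenbeck's subsolution argument \cite{Uh}. Since we need the dependence on $q$ to be polynomial, we prove it in the appendix.

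\begin{lem}\label{suplem} Let $F\in L^r$ be closed, with $d^*(|F|^{r-2}F)=-h\in L^{2n}$. For $s\leq R_0$, set $H:=s\big(s^{-n}\int_{B_{2s}(x)}|h|^{2n}\big)^{1/2n}$. Then
$$\sup_{B_s(x)}|F|^r\leq\big(q(1+H)\big)^{C(M)}\Big(1+s^{-n}\int_{B_{2s}(x)}|F|^r\Big).$$
\end{lem}

\begin{remark}\label{singrk} In particular, $F$ is bounded at every critical point. By (\ref{mono2}), H\"older's inequality and Lemma \ref{vanish}, $T(z)$ then vanishes near each point at which $s^{p-n}\int_{B_s}e\to0$. The singular set of a critical point therefore satisfies $\mathcal{H}^{n-p}(\spt T(z))=0$.
\end{remark}

\section{Limits of Critical Points as $\ep\to0$}

Throughout this section, $z_i$ is a sequence of critical points as in Theorem \ref{main}, with energy at most $\Lambda$. We usually drop the index $i$, which is always assumed to be large. Constants $C$ depend only on $M$, and terms $o(1)$ tend to zero as $i\to\infty$, uniformly in all centers and radii.

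\subsection{Approximate Calibrations}

By (\ref{regime}), any fixed power of $\ep^{r-1}$ or $\ep^{1/q}$ tends to $1$. Treating the cases $t\leq\ep^n$ and $t>\ep^n$ separately, we see that
\begin{equation}\label{powers}
t\leq(1+o(1))t^r+\ep^n\quad\text{for all }t\geq0.
\end{equation}
Moreover,
\begin{equation}\label{hbd}
\|h\|_{L^q}\leq\ep^{-1}(r\Lambda)^{1/q}\leq2/\ep.
\end{equation}
We apply Lemma \ref{suplem} with $s=\ep$. Here $H\leq C$ by (\ref{hbd}), and $\Theta(x,2\ep)\leq C\Lambda$ by (\ref{mono1}). Since $q=\ep^{-o(1)}$, we obtain
\begin{equation}\label{calib}
\|F\|^r_{L^\infty}\leq\ep^{-k-o(1)},\qquad\text{and hence}\qquad\|\omega\|_{L^\infty}\leq1+o(1).
\end{equation}

The next lemma shows that $F$ has little cancellation below the scale $\ep$.

\begin{lem}\label{nocancel} Let $\sqrt\ep\leq\rho\leq R_0$ and $\ep^2\leq s\leq\ep$. In normal coordinates about any point, let $0\leq\chi\leq1$ be supported in $B_{2\rho}$, with $|d\chi|\leq2/\rho$. Then
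$$\int\chi|F|^r\leq(1+C\rho+o(1))\int\chi|\Av_sF|+C\frac s\ep\int\chi|F|+C\sqrt\ep\int_{B_{3\rho}}|F|.$$
\end{lem}

\begin{proof} Set $\Omega:=*\omega$, so that $F\wedge\Omega=|F|^rdv_g$ and $|d\Omega|=|h|$. Cartan's formula gives
$$\Omega=\Av_s\Omega+d\mathsf{K}\Omega+\mathsf{K}d\Omega,\qquad\mathsf{K}\beta(x):=s^{-n}\int_{[-\frac s2,\frac s2]^n}\int_0^1\iota_v\beta(x-tv)\,dt\,dv.$$
By (\ref{calib}), we have $|\mathsf{K}\Omega|\leq Cs$. By H\"older's inequality and (\ref{hbd}),
$$|\mathsf{K}d\Omega|\leq Cs\|h\|_{L^q}\int_0^1(ts)^{-n/q}dt\leq Cs/\ep.$$

We wedge the decomposition of $\Omega$ with $\chi F$ and integrate. The last term contributes at most $C\frac s\ep\int\chi|F|$. Since $F$ is closed, the second term contributes at most $Cs\int|d\chi||F|$. For the first term, (\ref{calib}) gives
$$\int\chi F\wedge\Av_s\Omega=\int\Av_s(\chi F)\wedge\Omega\leq(1+C\rho+o(1))\int|\Av_s(\chi F)|.$$
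Finally, $\int|\Av_s(\chi F)-\chi\Av_sF|\leq C\frac s\rho\int_{B_{3\rho}}|F|$, and $s/\rho\leq\sqrt\ep$.
\end{proof}

\subsection{Clearing Out}

\begin{prop}\label{clear} There is $\eta_0(M)>0$ such that if $R\leq R_0$ and $\limsup_i\Theta_i(x_0,R)<\eta_0$, then $T(z_i)=0$ in $B_{R/8}(x_0)$ for all large $i$.
\end{prop}

\begin{proof} By monotonicity, $\Theta(y,t)\leq2^n\eta_0$ for all $y\in B_{R/2}(x_0)$ and $t\leq R/2$. We first show that $\alpha$ carries a definite fraction of the energy at these low densities, so that $\Theta$ decays like a power of the radius.

Fix $x\in B_{R/4}(x_0)$ and $\sqrt\ep\leq\rho\leq R/32$, and use normal coordinates about $x$. We apply Lemma \ref{nocancel} with $\chi=1$ on $B_\rho$ and $s=\delta_0\ep$. If $\delta_0(M)$ is small, (\ref{powers}) allows us to absorb the second term on the right. Since $\Av_s$ is the composition of $\Av^I_s$ with an average in the remaining variables, we get
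\begin{equation}\label{cl1}
\int_{B_\rho}|F|^r\leq C\sum_Is^{-k}\int_{B_{3\rho}}|f^I_s|+C\sqrt\ep\int_{B_{3\rho}}e+C\ep^n\rho^n.
\end{equation}

Cover $B_{3\rho}$ by a grid of $n$-cubes $U$ of side $s$. For each of them,
$$\theta_U:=s^{k-n}\int_{U_s}|F|\leq C\eta_0.$$
By (\ref{flux2}) and the Sobolev inequality, the average of $|f^I_s|^{n/(n-1)}$ over $U$ is at most $C\theta_U^{n/(n-1)}$. Every real number $f$ satisfies $|f|\leq\dist(f,\Z)+2|f|^{n/(n-1)}$. Together with (\ref{flux1}), these facts yield
$$s^{-k}\int_U|f^I_s|\leq C\int_{U_s}|\alpha/\ep|+C\eta_0^{\frac1{n-1}}\int_{U_s}|F|.$$
Summing over $U$, and using (\ref{cl1}) and (\ref{powers}), we find that
$$\int_{B_\rho}e\leq C\int_{B_{4\rho}}|\alpha/\ep|^r+C\big(\eta_0^{\frac1{n-1}}+\sqrt\ep\big)\int_{B_{4\rho}}e+C\ep^n\rho^n.$$

We estimate the first term on the right by integrating (\ref{mono1}) from $4\rho$ to $8\rho$. For $\eta_0(M)$ small, it follows that
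$$\Theta(x,\rho)\leq C_1\big(\Theta(x,8\rho)-\Theta(x,\rho)\big)+\tfrac12\Theta(x,8\rho)+\ep.$$
Thus $\Theta(x,\rho)\leq\lambda\Theta(x,8\rho)+\ep$, where $\lambda=(C_1+\frac12)/(C_1+1)<1$. By iteration, there is $c(M)>0$ such that
\begin{equation}\label{cl2}
\Theta(x,\sqrt\ep)\leq\ep^{2c}\quad\text{for all }x\in B_{R/4}(x_0)
\end{equation}
when $i$ is large.

Below the scale $s_0:=\ep^{1+c}$, we use the second monotonicity formula. Note that $p+r=kr$. For $t\leq s_0$, the estimates (\ref{mono2}), (\ref{calib}) and (\ref{cl2}) give
\begin{align*}
t^{p-n}\int_{B_t(x)}|\alpha|^r&\leq C\ep^r\big(s_0^{-r}\Theta(x,s_0)+s_0^p\|F\|^r_{L^\infty}\big)\\
&\leq C\big(\ep^{c(2-r)}+\ep^{cp-o(1)}\big)=o(1).
\end{align*}
By H\"older's inequality, $\int_{B_t(x)}|\alpha|\leq o(1)t^{n-k+1}$ for all such $x$ and $t$. Lemma \ref{vanish} completes the proof.
\end{proof}

Where there is no singularity, the gauge field screens the energy.

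\begin{lem}\label{screen} If $T(z)=0$ in $B_{2R}(x)$, then $\int_{B_R(x)}e\leq C\Lambda\ep/R$. If $T(z)=0$ in $M$, then $z=0$.
\end{lem}

\begin{proof} Let $\chi$ be a cutoff function supported in the region where $F=d\alpha$. Testing (\ref{outer}) with $\chi\alpha$, we get
$$r\int\chi e\leq\int|d\chi||\alpha||F|^{r-1}\leq C\ep\int|d\chi|\,e.$$
For the second assertion, take $\chi=1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We pass to a subsequence along which $e\,dv_g$, $|\alpha/\ep|^rdv_g$ and $S\,dv_g$ converge weakly to measures $\mu$, $\nu\leq\mu$ and $P\mu$, where $P$ is a field of symmetric endomorphisms. By (\ref{mono1}), Proposition \ref{clear} and Lemma \ref{screen},
\begin{equation}\label{dens}
C^{-1}s^m\leq\mu(B_s(x))\leq C\Lambda s^m\quad\text{for all }x\in\spt\mu,\ s\leq R_0.
\end{equation}
Proposition \ref{clear} shows that $\spt T(z_i)$ eventually lies in any given neighborhood of $\spt\mu$. Lemma \ref{screen} shows that it eventually meets any given ball centered on $\spt\mu$. This proves the Hausdorff convergence, and also that $z_i=0$ for large $i$ if $\mu=0$.

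\begin{lem}\label{rect} We have $\nu=0$, and $\mu$ is the weight of a stationary rectifiable $m$-varifold $V$. For $\mu$-almost every $x$, $P(x)$ is the projection onto the tangent plane of $V$.
\end{lem}

\begin{proof} By (\ref{mono1}) and Fatou's lemma, $\int_0^{R_0}s^{-m-1}\nu(B_s(x))\,ds<\infty$ for every $x$. In view of (\ref{dens}), it follows that $\liminf_{s\to0}\nu(B_s(x))/\mu(B_s(x))=0$ on $\spt\mu$. Hence $\nu=0$, by the differentiation theorem for measures.

Passing to the limit in (\ref{trace}) and the bounds preceding it, we now get $0\leq P\leq\mathrm{Id}$ and $\tr P=m$. Every such endomorphism is an average of orthogonal projections of rank $m$, and the average can be chosen to depend measurably on $P$ (cf. \cite{AS}). This defines an $m$-varifold $V$ with weight $\mu$, and $V$ is stationary because $\dv(P\mu)=0$. By (\ref{dens}) and Allard's rectifiability theorem (\cite{All1}, 5.5), $V$ is rectifiable. The description of $P$ follows.
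\end{proof}

It remains to prove integrality. As in \cite{Lin} and \cite{PS1}, we use Allard's strong constancy lemma (\cite{All2}, 1.(4)). It states that if nonnegative functions $g_i$ are bounded in $L^1(B^m_1)$, and $\nabla g_i=\dv Y_i+b_i$ with $Y_i,b_i\to0$ in $L^1$, then a subsequence converges in $L^1_{loc}$ to a constant.

Fix a point at which $\mu$ has an approximate tangent plane $P_0$ with multiplicity $\theta$, and at which $P$ is approximately continuous with value $P_0$. Choose normal coordinates $(x',y)\in\R^k\times\R^m$ there, with $P_0=\{0\}\times\R^m$, and let $I=(1,\ldots,k)$. By a diagonal argument, we can find radii $R=R_i\to0$ with $R\geq\sqrt\ep$ and the following property. After dilation by $1/R$, the measures $R^{-m}e$, $R^{-m}S$ and $R^{-m}|\alpha/\ep|^r$ converge on compact sets to $\theta\mathcal{H}^m\llcorner P_0$, $\theta P_0\,\mathcal{H}^m\llcorner P_0$ and $0$, respectively.

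Write $\phi\approx\phi'$ when $\|\phi-\phi'\|_{L^1(B_{4nR})}=o(R^m)$. The difference between $g$ and the Euclidean metric is negligible at this order. By (\ref{powers}) and (\ref{calib}), we have $\alpha/\ep\approx0$ and $e\approx|F|^r\approx|F|$. For a tangential index $l>k$, the integral of $e-S_{ll}$ is $o(R^m)$, so that $|F|^{r-2}|\iota_{\partial_l}F|^2\approx0$. We apply the Cauchy--Schwarz inequality, noting that $|F|^{r-1}\geq\frac12$ wherever $|F|\geq\ep^n$, to conclude that
\begin{equation}\label{tilt}
F\approx F_I\,dx^I,\qquad S_{la}\approx e\,\delta_{la}\quad\text{for all }l>k\text{ and }1\leq a\leq n.
\end{equation}

Fix a nonnegative $\psi\in C_c^\infty(B_1^k)$ which equals $1$ near the origin, and define the slice energies
$$g_i(y):=\int_{\R^k}\psi(x'/R)\,e(x',Ry)\,dx',\qquad y\in B^m_1.$$
We test $\dv S=0$ with the fields $R\,\psi(x'/R)Y(y/R)$, where $Y\in C_c^\infty(B_1^m,\R^m)$. By (\ref{tilt}), the result is that $g_i$ satisfies the hypotheses of Allard's lemma. Since $g_i\to\theta$ weakly, we obtain
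\begin{equation}\label{const}
g_i\to\theta\quad\text{in }L^1(B^m_{1/2}).
\end{equation}

Because $\alpha/\ep\approx0$, we can choose $s=s_i\geq\ep^2$ such that both $s/\ep\to0$ and $\alpha/s\approx0$. We apply Lemma \ref{nocancel} at this scale, with $\rho=nR$ and $\chi=1$ on $B_{nR}$. Moving an average onto $\chi$ costs only $o(R^m)$, so (\ref{tilt}) gives
$$\int\chi\,\Av^I_s|F_I|=\int\chi|F|^r+o(R^m)\leq\int\chi|\Av_sF_I|+o(R^m)\leq\int\chi|\Av^I_sF_I|+o(R^m).$$
Thus the nonnegative function $\Av^I_s|F_I|-|\Av^I_sF_I|$ has integral $o(R^m)$ over $B_{nR}$. Combining this with (\ref{flux1}), we arrive at
\begin{equation}\label{nearint}
s^{-k}\int_{B_{nR}}\dist\Big(\int_{Q^I_s(x)}|F_I|,\,\Z\Big)dx=o(R^m).
\end{equation}

Let $W\subset\R^k$ be a cube centered at the origin, whose side is a multiple of $s$ lying in $[R,R+s]$. For $w\in[0,s]^k$, set
$$G_i(w,y):=\int_{W+w}|F_I|(x',Ry)\,dx'.$$
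We tile $W+w$ by cubes of side $s$, and use the subadditivity of $\dist(\cdot,\Z)$. By (\ref{nearint}), the average of $\dist(G_i,\Z)$ over $[0,s]^k\times B^m_{1/2}$ tends to zero. The average of $|G_i(w,y)-g_i(y)|$ also tends to zero, because $|F_I|\approx e$ and the rescaled energy concentrates on $P_0$. It now follows from (\ref{const}) that $\theta\in\Z$. Hence $V$ is integral, and Theorem \ref{main} is proved. \qed

\section{The Palais--Smale Condition}

\subsection{Density Decay for Almost Stationary Tensors}

Marstrand's theorem \cite{Mar} states that if $\lim_{s\to0}s^{-\beta}\mu(B_s(x))$ exists in $(0,\infty)$ on a set of positive $\mu$-measure, then $\beta$ is an integer. We use it to obtain a definite gain at each scale, large enough to compensate for the lack of exact monotonicity.

\begin{prop}\label{decay} Let $\beta\in(0,n)\setminus\mathbb{N}$. Let $\mu_i$ be measures on $M$ of bounded mass, and let $P_i$ be uniformly bounded fields of symmetric endomorphisms, with $P_i\leq\mathrm{Id}$ and $\tr P_i\geq\beta$. Suppose that $\dv(P_i\mu_i)\to0$ in the norm of $(C^1)^*$. Then there are constants $c,C>0$, independent of $i$, and Borel sets $G_i$ with $\mu_i(M\setminus G_i)\to0$, such that
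$$\int_{G_i}s^{-\beta}\mu_i(B_s(y))\,d\mu_i(y)\leq Cs^c\quad\text{for all }s\in(0,1].$$
\end{prop}

\begin{proof} By the Hahn--Banach theorem, there are measures $\nu_i\geq0$ with $\nu_i(M)\to0$ such that
$$\Big|\int\langle P_i,\nabla X\rangle\,d\mu_i\Big|\leq\int(|X|+|\nabla X|)\,d\nu_i$$
for every vector field $X$. We claim that for each $\kappa>0$ there are $\tau\in(0,\frac1{10})$ and $\delta\in(0,R_0)$ with the following property: if $s\leq\delta$ and $\nu_i(B_{2s}(x))\leq\delta\mu_i(B_{2s}(x))$, then
\begin{equation}\label{gain}
\int_{B_s(x)}\mu_i(B_{\tau s}(y))\,d\mu_i(y)\leq\kappa\tau^\beta\mu_i(B_{2s}(x))^2.
\end{equation}

To prove the claim, let $\mathscr{M}$ be the set of measures $\mu$ of mass at most $1$ on $B_2\subset\R^n$ for which $t^{-\beta}\mu(B_t(y))$ is nondecreasing in $t\in(0,2-|y|)$, for every $y$. This set is weakly compact. The functions
$$\Phi_\tau(\mu):=\tau^{-\beta}(\mu\otimes\mu)\big(\{(y,y')\mid|y|\leq1,\ |y-y'|\leq\tau\}\big)$$
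are upper semicontinuous on $\mathscr{M}$. As $\tau\to0$, they decrease to the $\mu$-integral over $\overline{B}_1$ of the density $\lim_{t\to0}t^{-\beta}\mu(B_t(y))$. This integral vanishes by Marstrand's theorem. By Dini's theorem, we can therefore fix $\tau$ such that $\Phi_\tau<\kappa$ on $\mathscr{M}$.

Suppose that (\ref{gain}) fails for this $\tau$ along a sequence $\delta\to0$. Rescale the balls $B_{2s}(x)$ to $B_2$, and normalize the measures to have mass one. A subsequence converges to a measure $\mu$ with $\Phi_\tau(\mu)\geq\kappa$. Moreover, $\dv(P\mu)=0$ for some bounded field $P$ with $P\leq\mathrm{Id}$ and $\tr P\geq\beta$. Testing with radial vector fields shows that $\mu\in\mathscr{M}$. This contradiction proves the claim.

Let $G_i$ be the set of points $x$ such that $\nu_i(B_t(x))\leq\delta\mu_i(B_t(x))$ for all $t\leq2\delta$. By the Besicovitch covering theorem, $\mu_i(M\setminus G_i)\leq C\nu_i(M)/\delta\to0$. For each $s$, choose a maximal $s$-separated set $Z_s\subset G_i$, and define
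$$\Sigma(s):=\sum_{x\in Z_s}\mu_i(B_{4s}(x))^2\geq\int_{G_i}\mu_i(B_s(y))\,d\mu_i(y).$$
Let $s\leq\delta/2$ and $s':=\tau s/4$. The balls $B_{4s'}(x')$, $x'\in Z_{s'}$, have overlap at most $C(M)$, and each of them lies in some $B_{2s}(x)$ with $x\in Z_s$. Applying (\ref{gain}) at the radius $2s$, we get
$$\Sigma(s')\leq C(M)\sum_{x\in Z_s}\int_{B_{2s}(x)}\mu_i(B_{8s'}(y))\,d\mu_i(y)\leq C(M)\kappa\tau^\beta\Sigma(s).$$
If we choose $\kappa$ so that $4^\beta C(M)\kappa\leq\frac12$, then $(s')^{-\beta}\Sigma(s')\leq\frac12s^{-\beta}\Sigma(s)$. The proposition follows by iteration.
\end{proof}

\subsection{Proof of Theorem \ref{psthm}}

In this proof, constants may depend on $\ep$, $r$ and the energy bound. The forms $h_i$ are bounded in $L^q$, so the forms $F_i$ are uniformly bounded by Lemma \ref{suplem}. Let $\mathsf{G}$ be the Green operator of the Hodge Laplacian.

We begin with $F_i$. In the Hodge decomposition of $\omega_i$, the coexact part pairs to zero with closed forms. The exact part $-d\mathsf{G}h_i$ and the harmonic part are precompact in $L^q$. Along a subsequence, therefore, $\int\langle F_i-F_j,\omega_i-\omega_j\rangle\to0$ as $i,j\to\infty$. By the elementary inequality
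\begin{equation}\label{monot}
\langle a-b,|a|^{r-2}a-|b|^{r-2}b\rangle\geq c|a-b|^2(|a|+|b|)^{r-2}
\end{equation}
and H\"older's inequality, this subsequence of $F_i$ is Cauchy in $L^r$.

For $\alpha_i$, we apply Proposition \ref{decay} with $\beta=n-p$ and
$$\mu_i:=(e_\ep(z_i)+C_2)\,dv_g,\qquad P_i\mu_i:=(S(z_i)+C_2g)\,dv_g.$$
By (\ref{trace}), the trace condition holds once $pC_2\geq\sup_i\|F_i\|^r_{L^\infty}$. Fix $\eta>0$. Summing the conclusion of the proposition over dyadic scales, we find $\rho>0$ and, for large $i$, sets $H_i$ such that
$$\mu_i(M\setminus H_i)\leq\eta,\qquad\mu_i(B_s(y))\leq\eta s^{n-p}\quad\text{for all }y\in H_i,\ s\leq2\rho.$$
Write $h_i=h_i'+h_i''$, where $h_i':=h_i{\bf 1}_{H_i}$. Since $h_i$ is coexact,
$$h_i=d^*\zeta_i+d^*d\mathsf{G}h_i'',\qquad\zeta_i:=d\mathsf{G}h_i'\in W^{1,q}.$$
The Calder\'on--Zygmund inequality gives $\|d^*d\mathsf{G}h_i''\|_{L^q}\leq C\eta^{1/q}$.

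Any ball which meets $H_i$ is contained in a ball of twice the radius centered in $H_i$. Hence, with $\gamma=k-p=1-p/q$, we have
$$\int_{B_s(x)}|h_i'|\leq C\eta^{1/q}s^{n-1+\gamma}\quad\text{for all }x\in M,\ s\leq\rho.$$
The kernel of $d\mathsf{G}$ is $O(\dist^{1-n})$, and its gradient is $O(\dist^{-n})$. Summing over dyadic annuli, we see that the forms $\zeta_i$ are uniformly bounded, and that in charts
$$|\zeta_i(x)-\zeta_i(x')|\leq C\eta^{1/q}|x-x'|^\gamma+C(\rho)|x-x'|.$$
A subsequence of $\zeta_i$ therefore converges uniformly, and along it
$$\limsup_{i,j\to\infty}\|\zeta_i-\zeta_j\|_{C^{0,\gamma}}\leq C\eta^{1/q}.$$

Applying Lemma \ref{holder} to $z_i-z_j\in\X^r$, we conclude that
$$\limsup_{i,j\to\infty}\int_M\langle\alpha_i-\alpha_j,h_i-h_j\rangle\leq C\eta^{1/q},$$
with $C$ independent of $\eta$. By (\ref{monot}) and a diagonal argument as $\eta\to0$, a subsequence of $\alpha_i$ is Cauchy in $L^r$. The limit of $z_i$ lies in the closed set $\X^r$, and both Euler--Lagrange equations pass to the strong limit. \qed

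\section{Min-Max Critical Points}

\subsection{Comparison with the Mass of Integral Cycles}

Let $\mathcal{Z}_m$ denote the space of integral $m$-cycles in $M$, with the flat metric. By the Federer--Fleming compactness theorem (\cite{Fed}, 4.2.17), the sets $\{\Ms\leq L\}\subset\mathcal{Z}_m$ are compact. On these sets, the flat metric and the norm of $(C^1)^*$ induce the same topology. The next proposition says that $E_\ep$ $\Gamma$-converges to the mass, with recovery sequences that depend continuously on the cycle.

\begin{prop}\label{gamma} Assume \eqref{regime}.
\begin{enumerate}
\item If $\ep_i\to0$ and $(\alpha_i,F_i)\in\X^{r_i}$ has bounded energy, then a subsequence of $F_i$ converges in $(C^1)^*$ to some $T\in\mathcal{Z}_m$ with $\Ms(T)\leq\liminf_iE_{\ep_i}(\alpha_i,F_i)$.
\item There are additive maps $J_\ep:\mathcal{Z}_m\to\X^r$ which are continuous on sets of bounded mass. Uniformly on such sets, the pair $(\alpha,F)=J_\ep T$ satisfies $F\to T$ in $(C^1)^*$ and $E_\ep(\alpha,F)\leq\Ms(T)+o(1)$.
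\end{enumerate}
\end{prop}

\begin{proof} (1) By (\ref{powers}), we have $\alpha_i\to0$ in $L^1$ and $\int|F_i|\leq E_{\ep_i}(\alpha_i,F_i)+o(1)$. So a subsequence of $F_i$ converges to a real cycle $T$ with the stated mass bound. For fixed $I$ and $s$, the fluxes $f^I_s$ of $F_i$ converge in $L^1_{loc}$ by (\ref{flux2}), and their limit is integer-valued by (\ref{flux1}).

It follows that almost every slice of $T$ by a coordinate $k$-plane is a finite signed measure which gives integer mass to almost every small cube of rational side. The atoms of such a measure are integers, and its non-atomic part vanishes on almost all small cubes. It is therefore a finite integer combination of Dirac masses. By White's theorem \cite{Wh}, a flat chain of finite mass is rectifiable when almost all of these slices are. Thus $T$ is rectifiable, and its multiplicity is an integer because that of its slices is.

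(2) Let $\Delta$ be the nonnegative Hodge Laplacian, set $t:=\ep^4$, and define
$$F:=\exp(-t\Delta)T,\qquad\alpha:=-\int_0^td^*\exp(-\tau\Delta)T\,d\tau.$$
Then $F-d\alpha=T$. For a $k$-simplex $\Sigma$, the left side of (\ref{quant}) is, up to sign, the density of the push-forward of $T\times\Sigma$ under $(a,b)\mapsto a-b$. That push-forward is an integer rectifiable $n$-current, so (\ref{quant}) holds.

Standard heat kernel bounds give
$$\|F\|_{L^1}\leq\exp(Ct)\Ms(T),\quad\|F\|_{L^\infty}\leq Ct^{-\frac n2}\Ms(T),\quad\|\alpha\|_{L^r}\leq Ct^{\frac12-\frac n{2q}}\Ms(T).$$
The energy estimate follows from these and (\ref{regime}). Continuity holds because both operators are norm limits of smoothing operators from measures to $L^r$.
\end{proof}

\subsection{Widths and the Proof of Theorem \ref{minmax}}\label{widths}

We first record the usual consequence of the Palais--Smale condition.

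\begin{lem}\label{deform} If $c>0$ is not a critical value of $E_\ep$, there is $\delta>0$ with the following property. For every compact metric space $K$ and continuous map $\Gamma_0:K\to\X^r$, there is a homotopy $\Gamma_t$ with $E_\ep\circ\Gamma_t\leq E_\ep\circ\Gamma_0$, such that $E_\ep\circ\Gamma_1\leq c-\delta$ wherever $E_\ep\circ\Gamma_0\leq c+\delta$.
\end{lem}

\begin{proof} The energy is a power of a uniformly convex norm, so its minimizer on $z+\mathcal{V}$ depends continuously on $z$. Moving linearly to this minimizer does not increase the energy. We may therefore assume that each $\Gamma_0(y)$ solves (\ref{outer}).

By Theorem \ref{psthm}, there is $\delta_1\in(0,1)$ such that every solution $z$ of (\ref{outer}) with $|E_\ep(z)-c|\leq\delta_1$ admits a smooth field $X$ with $\|X\|_{C^1}\leq1$ and $\int\langle S(z),\nabla X\rangle<-\delta_1$. Cover the compact set $K_0:=\{|E_\ep\circ\Gamma_0-c|\leq\delta_1\}$ by finitely many open subsets of $\{|E_\ep\circ\Gamma_0-c|<2\delta_1\}$, on each of which a single field $X_l$ works. Choose continuous functions $\psi_l\geq0$ supported in these sets, such that $\psi:=\sum\psi_l\leq1$, with equality on $K_0$.

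Now push $\Gamma_0(y)$ forward by $\exp(t\sum\psi_l(y)X_l)$. By (\ref{expand}), the energy drops by at least $t\delta_1\psi(y)/2$ for $0\leq t\leq t_1(M,c,\delta_1)$. We can thus take $\delta=\min\{\delta_1,t_1\delta_1/4\}$.
\end{proof}

A \emph{$\delta$-fine family} is a map $\varphi$ from the vertices of a cubical grid on $[0,1]^j$ to $\mathcal{Z}_m$, which vanishes on the boundary, and whose values at adjacent vertices are within flat distance $\delta$. We use the following facts from Almgren's work \cite{A1} (see also \cite{Pi}, Chapter 4). For $\delta\leq\delta(M)$, each $\delta$-fine family has a class $\Psi(\varphi)\in H_{m+j}(M;\Z)$. Two such families on the same grid have the same class if they are within distance $\delta$ at each vertex. Finally, the width
$${\bf L}_m(\xi):=\lim_{\delta\to0}{\bf L}_{m,\delta}(\xi),\qquad{\bf L}_{m,\delta}(\xi):=\inf\{\max\Ms\circ\varphi\mid\varphi\text{ is $\delta$-fine},\ \Psi(\varphi)=\xi\},$$
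is finite, and it is positive for $\xi\neq0$.

\begin{proof}[Proof of Theorem \ref{minmax}] Let $L:={\bf L}_m(\xi)$ and $K:=\{\Ms\leq L+1\}\subset\mathcal{Z}_m$. Choose $\frac1l$-fine families $\varphi_l$ in the class $\xi$, with values in $K$, such that $\max\Ms\circ\varphi_l\to L$. Let $\Pi_\ep$ be the set of continuous maps $\Gamma:K\to\X^r$ which can be joined to $\Gamma_0=J_\ep$ by a homotopy satisfying $E_\ep\circ\Gamma_t\leq E_\ep\circ J_\ep$. Note that $\Gamma_t(0)=0$ along any such homotopy. Define
$$c_\ep:=\inf_{\Gamma\in\Pi_\ep}\limsup_{l\to\infty}\max E_\ep\circ\Gamma\circ\varphi_l.$$
By Lemma \ref{deform}, $c_\ep$ is a critical value whenever it is positive. By Proposition \ref{gamma}(2), $\limsup_{\ep\to0}c_\ep\leq L$. It remains to prove the matching lower bound.

Fix a small $\delta>0$. Choose $\eta>0$ such that cycles of mass at most $L+3$ which are $3\eta$-close in $(C^1)^*$ are $\delta$-close in the flat metric. Proposition \ref{gamma}(1) and a contradiction argument show the following for small $\ep$. To each $z=(\alpha,F)$ with $E_\ep(z)\leq L+2$, we can assign a cycle $\Pi(z)\in\mathcal{Z}_m$ such that
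$$\|F-\Pi(z)\|_{(C^1)^*}<\eta,\qquad\Ms(\Pi(z))\leq E_\ep(z)+\delta,\qquad\Pi(0)=0.$$
No continuity of this assignment is needed.

Let $\Gamma_t$ be a homotopy as above. It is uniformly continuous on $K\times[0,1]$. For large $l$, the families $\Pi\circ\Gamma_t\circ\varphi_l$ are therefore $\delta$-fine, and they are $\delta$-close to each other for nearby values of $t$. At $t=0$ the family is $\delta$-close to $\varphi_l$, if $\ep$ is small. All of these families thus belong to the class $\xi$, and so ${\bf L}_{m,\delta}(\xi)\leq c_\ep+\delta$. Letting $\ep\to0$ and then $\delta\to0$, we conclude that $c_\ep\to L$.
\end{proof}

\section{Mountain Pass $p$-Harmonic Maps}\label{maps}

In this section, $p\in(1,n)$ is an arbitrary non-integer exponent.

\begin{proof}[Proof of Theorem \ref{pharm}] We may assume that $u_i\rightharpoonup u$ in $W^{1,p}$ and that $\|du_i\|_{L^p}\to\ell$. For strong convergence, it suffices to show that $\ell\leq\|du\|_{L^p}$.

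Set $\mu_i:=|du_i|^pdv_g$. The stress-energy tensors $|du_i|^pg-p|du_i|^{p-2}du_i^*du_i$ satisfy the hypotheses of Proposition \ref{decay} with $\beta=n-p$; let $G_i$ be the resulting sets. Denote by $w^\rho$ a standard mollification of $w$ at scale $\rho$. At each Lebesgue point $y$ of $u_i$, the Poincar\'e inequality gives
$$|u_i(y)-u_i^\rho(y)|\leq C\sum_{s=2^{-l}\rho,\ l\geq0}\big(s^{p-n}\mu_i(B_s(y))\big)^{1/p}.$$
Hence $\int_{G_i}|u_i-u_i^\rho|\,d\mu_i\leq C\rho^{c/p}$. Since $u_i^\rho\to u^\rho$ uniformly, the sets $D_i:=\{|u_i-u^\rho|>\lambda\}$ satisfy
\begin{equation}\label{badset}
\limsup_{i\to\infty}\mu_i(D_i)\leq C\rho^{c/p}/\lambda
\end{equation}
for every $\lambda>0$.

The variations (\ref{mapvar}) with $X=0$ give
$$\int_M|du_i|^{p-2}\langle du_i,d\psi\rangle\leq C\|\psi\|_{L^\infty}+o(1)\|d\psi\|_{L^p},$$
where the first term accounts for the second fundamental form of $N$. Let $\psi$ be the composition of $u_i-u^\rho$ with the nearest-point projection onto $\overline{B}_\lambda\subset\R^L$. Then $d\psi=du_i-du^\rho$ outside $D_i$, and $|d\psi|\leq|du_i|+|du^\rho|$ on $D_i$. Therefore
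$$\int_M|du_i|^p\leq\int_M|du_i|^{p-1}|du^\rho|+2\mu_i(D_i)+C\lambda+o(1).$$
We let $i\to\infty$, then $\rho\to0$, and then $\lambda\to0$. By (\ref{badset}), we get $\ell^p\leq\ell^{p-1}\|du\|_{L^p}$. So $u_i\to u$ strongly, and $|\delta E_p|(u)=0$; that is, $u$ is a stationary $p$-harmonic map.

The first variation along (\ref{mapvar}) is continuous in $u$ and linear in $(\psi,X)$. Moreover, the remainder in the first-order expansion of $E_p(u_t)$ is $o(t)$, uniformly for bounded $E_p(u)$ and bounded $(\psi,X)$. The partition of unity argument of Lemma \ref{deform} therefore applies to $E_p$, and it moves only maps whose energy is close to $c$. If $c=\gamma_p(u,v)>\max\{E_p(u),E_p(v)\}$ were not a critical value, we could deform a nearly optimal path below the level $c$ while fixing its endpoints. This contradicts the definition of $\gamma_p(u,v)$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{suplem}}

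We begin by regularizing the equation. Recall that $\omega=|F|^{r-2}F\in L^q\subset L^2$. For $\delta\in(0,1)$, let $F_\delta$ minimize
$$\mathcal{J}_\delta(F'):=\int_M\frac1r(\delta+|F'|^2)^{r/2}+\frac\delta2|F'|^2-\langle\omega,F'\rangle$$
among closed forms $F'\in L^2$. The integrand of $\mathcal{J}_0$ has its unique minimum at $F$, and $F$ is an $L^r$ limit of smooth closed forms. It follows that $F_\delta\to F$ in $L^r$ and $\delta\|F_\delta\|^2_{L^2}\to0$. The Euler--Lagrange equation is
$$d^*(\varrho F_\delta)=-h,\qquad\varrho:=(\delta+t^2)^{\frac{r-2}2}+\delta,\quad t:=|F_\delta|.$$
As a function of $t$, the coefficient satisfies $(r-2)\varrho\leq t\varrho'\leq0$.

Next, we check that $F_\delta\in W^{1,2}$. In $\mathcal{J}_\delta$ we may replace $\omega$ by its closed part, which lies in $W^{1,2}$. If $\phi_\tau$ is the flow of a vector field, uniform convexity then gives
\begin{align*}
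c\|\phi_\tau^*F_\delta-F_\delta\|_{L^2}^2&\leq\mathcal{J}_\delta(\phi_\tau^*F_\delta)+\mathcal{J}_\delta(\phi_{-\tau}^*F_\delta)-2\mathcal{J}_\delta(F_\delta)\\
&\leq C\tau^2+C|\tau|\,\|\phi_\tau^*F_\delta-F_\delta\|_{L^2},
\end{align*}
with constants independent of $\tau$. Hence all Lie derivatives of $F_\delta$ belong to $L^2$.

Set $v:=\sqrt\varrho\,t$, so that $\frac12v\leq tv'\leq v$. For $\lambda\geq2$ and a cutoff function $\chi$, define
$$b:=(1-\lambda/v)_+,\qquad\phi:=\chi^2b.$$
On the set $\{v>\lambda\}$ we have $t\geq1$, $\varrho t\geq\frac12$, $b'\geq0$ and $\frac12\leq b+tb'\leq1$.

We apply the integrated Weitzenb\"ock formula to the pair of $W^{1,2}$ forms $\varrho F_\delta$ and $\phi F_\delta$. Since $F_\delta$ is closed,
$$\langle d(\varrho F_\delta),d(\phi F_\delta)\rangle=t^2\langle d\varrho,d\phi\rangle-\langle\iota_{\nabla\varrho}F_\delta,\iota_{\nabla\phi}F_\delta\rangle.$$
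The formula therefore becomes
$$\int\phi\big(\varrho|\nabla F_\delta|^2+t\varrho'|dt|^2\big)+\varrho t\,\mathsf{B}(\nabla t,\nabla\phi)=-\int\langle h,d^*(\phi F_\delta)\rangle-\int\phi\varrho\langle\mathcal{R}F_\delta,F_\delta\rangle.$$
Here $\mathcal{R}$ is the curvature term, and
$$\mathsf{B}(X,Y):=\langle X,Y\rangle+\frac{\varrho'}{t\varrho}\langle\iota_XF_\delta,\iota_YF_\delta\rangle$$
satisfies $(r-1)g\leq\mathsf{B}\leq g$.

Since $|dt|\leq|\nabla F_\delta|$ and $r-1\geq1/q$, the left side is at least
$$\frac1q\int\chi^2\varrho\big(b|\nabla F_\delta|^2+tb'|dt|^2\big)-2\int\chi b\varrho t|dt||d\chi|.$$
Using $1\leq2\varrho t$ on $\{v>\lambda\}$, we can bound the right side by
$$C\int\varrho t|h|\big(\chi^2b|\nabla F_\delta|+\chi^2tb'|dt|+\chi bt|d\chi|\big)+C\int\chi^2b\varrho t^2.$$
Young's inequality now gives
\begin{equation}\label{cacc}
\int_{\{v>\lambda\}}\chi^2|dv|^2\leq Cq^2\int_{\{v>\lambda\}}v^2\big(|d\chi|^2+\chi^2(1+|h|^2)\big).
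\end{equation}

The rest is De Giorgi's iteration. Rescale $B_{2s}(x)$ to $B_2$, and set
$$a:=\frac{2n}{n-1},\qquad a^*:=\frac{2n}{n-2},\qquad D:=Cq(1+H).$$
For $0\leq\chi\leq1$, the estimate (\ref{cacc}) and the inequalities of H\"older and Sobolev yield
$$\|\chi(v-\lambda)_+\|_{L^{a^*}}\leq D(1+\|d\chi\|_{L^\infty})\|v\|_{L^a(\{v>\lambda\}\cap\spt\chi)}.$$
Given $1\leq R_1<R_2\leq2$, let $Y_l$ be the $L^a$ norm of $(v-(2-2^{-l})\lambda)_+$ on the ball of radius $R_1+2^{-l}(R_2-R_1)$. The preceding estimate and Chebyshev's inequality give
$$Y_{l+1}\leq\frac{C^{l+1}D}{R_2-R_1}\,Y_l\,(Y_l/\lambda)^{1-a/a^*}.$$
Hence $Y_l\to0$ if $\lambda\geq2+(D/(R_2-R_1))^C\|v\|_{L^a(B_{R_2})}$, and then $v\leq2\lambda$ on $B_{R_1}$. Interpolating $L^a$ between $L^2$ and $L^\infty$, and absorbing the supremum by the usual iteration over radii, we obtain
$$\sup_{B_1}v\leq D^C\big(1+\|v\|_{L^2(B_2)}\big).$$

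Finally, $v^2\leq|F_\delta|^r+\delta|F_\delta|^2$, and $v^2\to|F|^r$ almost everywhere along a sequence $\delta\to0$. The lemma follows. \qed

\end{document}
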